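\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Reduced Whitehead groups in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\m{\mathfrak{m}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\nr}{nr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

The reduced Whitehead group $SK_1(A)$ of a central simple algebra $A$
is the kernel of the reduced norm on $K_1(A)$. For a division algebra,
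it is the group of elements of reduced norm 1 modulo commutators.
It vanishes when the index is squarefree \cite{Wang}, and when the center
has cohomological dimension at most 2 \cite{Yan}, \cite{Sus85}.
Platonov found nonzero examples in dimension 4 \cite{Plat}.
The assertion that $SK_1$ vanishes in dimension 3 goes back
to \cite{Sus91} and is known as Suslin's conjecture. In characteristic $p$,
the dimension at the prime $p$ is taken in Kato's sense \cite{Kato82}.
It is at most 3 whenever $[F:F^p]\leq p^2$.

We prove Suslin's conjecture for two classes of fields $F$
of characteristic $p$ and dimension 3:
\begin{itemize}
\item[(a)] function fields of curves over a local field $\F_q((t))$;
\item[(b)] finite extensions of $\F_p((x,y))$, or equivalently, fraction
fields of 2-dimensional complete noetherian local domains
of characteristic $p$ with finite residue field.
\end{itemize}
That is, $SK_1(A)=0$ for every central simple algebra $A$ over such a field,
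with no condition on the index, the exponent, or the ramification
(Theorem \ref{main}). The main case is that of a {\it $p$-algebra},
meaning an algebra whose index is a power of $p$. For these algebras
we also find the image of the reduced norm. It is the kernel
of the cup product with the Brauer class (Theorem \ref{rost}).

The earlier results in dimension 3 mostly assume that the index is small
or that the ramification is tame. Rost and Merkurjev settled index 4
in characteristic not 2 \cite{Merk}. Soman treated henselian fields,
with index prime to the residue characteristic \cite{Soman}.
The closest result to ours is due to Bhaskhar. She proved the vanishing
over function fields of $p$-adic curves, for algebras of odd prime exponent
$\ell\neq p$, in the presence of the $\ell^2$th roots of unity \cite{Bha}.
Pei has a unitary analog in exponent 2 for $p\neq 2$ \cite{Pei}.
Wild algebras of any index are understood over 2-dimensional local fields
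\cite{Kato79}, \cite{Mats}. As for the image of the reduced norm,
Parimala, Preeti and Suresh determined it over curves over local fields
when the index is prime to $p$ \cite{PPS}. Hu treated complete discretely
valued fields with global residue field, for algebras that are tame
or have exponent $p$ \cite{Hu}.

The proof has a local part and a global part. The local part
(Theorem \ref{local}) covers the henselization of $F$ at every
valuation of rank 1, discrete or not. It rests on the fact that
corestriction along a wild extension of degree $p$ is bijective
on Kato's cohomology in degree 3. In the global part, we glue
local expressions of an element as a product of commutators.
Field patching is usually applied to homogeneous spaces \cite{HHK},
and the variety of such expressions does not come with a transitive
group action. We show that it has enough rational flows to take the place
of one (Proposition \ref{flows}). Two local expressions differ
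by an element of $K_2$ of an algebra over a 2-dimensional local field.
At this one point we use a recent preprint of Matsukawa
(Theorem \ref{mats} below). Our arguments do not reach arbitrary
fields of dimension 3.

\tableofcontents

\section{Background on reduced norms}
\label{background}

All fields have characteristic $p>0$. We write $G[n]$ and $G\{p\}$
for the $n$-torsion and the $p$-primary torsion of an abelian group $G$.
For a field $K$, let
$$H(K)=H^3(K,\Q_p/\Z_p(2))=\varinjlim_r H^1(K,W_r\Omega^2_{\log})$$
be Kato's group \cite{Kato82}. By the Bloch--Kato--Gabber theorem \cite{BK},
the $r$th term of the limit is $H(K)[p^r]$. The absolute Galois group
of $K$ has $p$-cohomological dimension at most 1. So $H(K)$ is divisible,
and for a finite separable extension $L/K$ the corestriction
$H(L)[p^r]\to H(K)[p^r]$ is onto. When $L/K$ is Galois, it identifies
$H(K)[p^r]$ with the coinvariants of $H(L)[p^r]$.

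The groups $\Br(K)[p]$ and $H(K)[p]$ are the quotients of $\Omega^1_K$
and $\Omega^2_K$ by the exact forms and the forms $(a^p-a)\eta$,
where $\eta$ is a product of forms $\dlog u=du/u$. Write $[a,u)$
and $[a,u,w)$ for the classes of $a\dlog u$ and $a\dlog u\wedge\dlog w$.
The Brauer class $[a,u)$ has index 1 or $p$.

For $\alpha\in\Br(K)\{p\}$, cup product is a homomorphism $K^*\to H(K)$,
$c\mapsto\alpha\cup c$. Let $R(\alpha)$ be its kernel and $M(\alpha)$
its image. We write $K_1(\alpha)$, $SK_1(\alpha)$, and
$\Nrd(\alpha)\subset K^*$ for the $K_1$-group, the reduced Whitehead group,
and the group of reduced norms of any algebra in the class $\alpha$.
For $L/K$ finite, the transfer $\cores\colon K_1(\alpha_L)\to K_1(\alpha)$
satisfies $\Nrd\circ\cores=N_{L/K}\circ\Nrd$. The group $SK_1(\alpha)$
is killed by the index, and so it injects into $SK_1(\alpha_L)$
if $[L:K]$ is prime to $p$.

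Let $D$ be the division algebra of class $\alpha$, with $K$ infinite.
Since $SL_1(D)$ is unirational, each reduced norm is the reduced norm
of a regular semisimple element. It is therefore a norm
from a separable maximal subfield. In particular,
$\Nrd(\alpha)\subset R(\alpha)$. The following is Gille's version
in characteristic $p$ of theorems of Merkurjev and Suslin
\cite[Th\'eor\`emes 6 and 7]{Gille}.

\begin{theorem}
\label{gille}
We have $\Nrd(\alpha)=R(\alpha)$ if $\alpha$ has index $p$. If $H(L)=0$
for all finite separable $L/K$, then $\Nrd(\alpha)=K^*$ for all
$\alpha\in\Br(K)\{p\}$.
\end{theorem}

The next two lemmas are the induction of Wang and Yanchevskii
\cite{Wang}, \cite{Yan}, arranged so as to keep track of the failure
of the reduced norm to be onto.

\begin{lemma}
\label{wang}
Let $E/K$ be cyclic of degree $p$, with generator $\sigma$. Suppose that
$SK_1(\alpha_E)=0$ and $\Nrd(\alpha_E)=R(\alpha_E)$. There is
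a homomorphism
$$z_{E/K}\colon M(\alpha_E)^{\sigma}/\res M(\alpha)\to SK_1(\alpha)$$
with image $SK_1(\alpha)\cap\cores K_1(\alpha_E)$.
If $T/K$ is finite, separable and linearly disjoint from $E$,
and $\alpha_{ET}$ satisfies the same hypotheses, then
$z_{E/K}\circ\cores_{ET/E}=\cores_{T/K}\circ z_{ET/T}$.
\end{lemma}

\begin{proof}
If $\alpha\cup b$ is fixed by $\sigma$, then $\sigma(b)/b=\Nrd(y)$
for a unique $y\in K_1(\alpha_E)$. Send $\alpha\cup b$ to $\cores(y)$.
This is zero for $b\in K^*$. It is also zero for $b=\Nrd(y')$,
since then $y=\sigma(y')-y'$. So the map is well defined.
Hilbert's Theorem 90 gives its image, and the last formula follows
from the uniqueness of $y$.
\end{proof}

\begin{lemma}
\label{subfield}
Let $a\neq 1$ be an element of $D$ of reduced norm 1. Then $K(a)$
contains a separable extension $L\neq K$. For any such $L$, there is
an extension $K'/K$ of degree prime to $p$ and a cyclic extension $E/K'$
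of degree $p$, both inside the Galois closure of $L$, such that
$\ind\alpha_E<\ind\alpha$ and the class of $a$ in $SK_1(\alpha_{K'})$
is a transfer from $K_1(\alpha_E)$.
\end{lemma}

\begin{proof}
If $a$ were purely inseparable over $K$, then it would be a $p$-power
root of unity, and so equal to 1. Take $K'$ to be the fixed field
of a Sylow $p$-subgroup in the Galois closure of $L$. Then $LK'$ contains
a cyclic extension $E$ of $K'$ of degree $p$. The element $a$ lies
in the centralizer of $E$ in $D_{K'}$, which has class $\alpha_E$.
\end{proof}

\section{Valuations and wild symbols}
\label{symbols}

In this section we compute $H(K)$ for the henselian fields that occur
in the proof, and we show that wild Brauer classes of order $p$
are symbols.

From now on, $F$ is a field as in (a) or (b). Let $\Lambda$ be $\F_q[[t]]$
in case (a), and the integral closure of $\F_p[[x,y]]$ in $F$ in case (b).
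A {\it model} is a regular integral scheme, projective over $\Lambda$,
with function field $F$ and with closed fiber of pure dimension 1.
By resolution for excellent surfaces \cite{Lip}, models are cofinal
among the integral projective $\Lambda$-schemes with function field $F$,
and any divisor acquires simple normal crossings after blowing up points.
We have $[F:F^p]=p^2$. Regular parameters at a closed point of a model
form a $p$-basis of its local ring.

Let $v$ be a valuation of rank 1 on $F$, nonnegative on $\Lambda$,
with henselization $K$ and residue field $\kappa$. There are three types,
each preserved by finite separable extensions of $K$.

{\it Type I}: $\kappa$ is not algebraic over $\F_p$. Then the center
of $v$ on some model is a divisor. So $v$ is discrete,
and $\kappa$ is a local or global field. We apply the name ``type I''
to any henselian discretely valued field $K$ with such a residue field
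and with $[K:K^p]=p^2$. Choose a unit $x$ whose residue is not
in $\kappa^p$, and a uniformizer $y=\pi$.

{\it Type II}: the value group has rational rank 2. Make the divisors
of two functions with independent values have normal crossings.
The center of $v$ is then a closed point with parameters $x,y$
whose values are independent. So $v$ is monomial in $x$ and $y$,
the field $\kappa$ is finite, and $\kappa[x^{\pm1},y^{\pm1}]$
is dense in $K$.

{\it Type III}: all other cases. The center of $v$ on each model
is a closed point, and the value group has rational rank 1.

In types I and II, each $a\in K$ has a unique expression
$$a=\sum_{0\leq i,j<p}a_{ij}^p\,x^iy^j,$$
and $v(a)$ is the least valuation of a term. It follows that every
$\dlog u$ lies in the lattice $O_K\dlog x\oplus O_K\dlog y$. We use this
lattice to define the valuation of a differential form. A form of positive
valuation has class zero, by Hensel's lemma.

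Put $C(a)=a_{00}$. Then $C^n(a)\in O_K$ for large $n$. In type I, this
holds because $v(Ca)\geq v(a)/p$. In type II, $a$ is a Laurent polynomial
plus an element of $O_K$, and a power of $C$ kills each nonconstant
monomial. Since $[a,x,y)=[Ca,x,y)$, every element of $H(K)[p]$
is represented by a form of nonnegative valuation.

In type I, write $\iota\colon\Br(\kappa)\to\Br(K)$ for the unramified lift.

\begin{lemma}
\label{H}
(1) In type I, the map $\delta\mapsto\iota(\delta)\cup\pi$ is
an isomorphism $\Br(\kappa)\{p\}\to H(K)$, independent of $\pi$.

(2) In type II, $H(K)[p]\cong\Z/p$, generated by $[c,x,y)$
for any $c\in\kappa$ with nonzero trace to $\F_p$.

(3) In type III, $H(K)=0$.

(4) Let $E/K$ be separable of degree $p$. Suppose that $K$ has type II,
or that $K$ has type I and $E/K$ is not unramified. Then
$\cores\colon H(E)\to H(K)$ is an isomorphism.
\end{lemma}

\begin{proof}
(1) Both groups are divisible, so it is enough to look at $p$-torsion.
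Use the ramification filtration of Kato and Izhboldin \cite{Kato82},
\cite{Izh}, in the form proved for arbitrary discrete valuations
by Totaro \cite[Theorem 2.3]{Tot}. Its wild graded pieces are
$\Omega^2_\kappa$ or
$\Omega^2_\kappa/Z^2_\kappa\oplus\Omega^1_\kappa/Z^1_\kappa$,
where $Z^i_\kappa$ denotes the closed forms. The residue maps its tame part
onto $\Br(\kappa)[p]$, with kernel $H(\kappa)[p]$.
Here $\Omega^2_\kappa=0$. So the wild pieces vanish and $H(\kappa)=0$.
The latter also gives $\iota(\delta)\cup u=0$ for units $u$.

(2) We have seen that the classes $[c,x,y)$ with $c\in\kappa$ exhaust
$H(K)[p]$. Sending $[a,x,y)$ to the trace of the constant term of $a$
is well defined, and it gives the isomorphism.

(3) After replacing $F$ by a finite extension inside $K$, a given
element of $H(K)[p]$ comes from a nonzero form $\omega\in\Omega^2_F$.
Choose a model on which the divisor of $\omega$ has simple normal crossings.
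As long as the center of $v$ is a node of this divisor or its total
transform, blow it up. This runs the Euclidean algorithm on the values
of the two parameters. It stops, since the rational rank is 1.
We reach a local ring $S$ with parameters $x,y$ such that
$\omega=a\dlog x\wedge\dlog y$ with $a\in x^{-n}yS$ and $n\geq 0$.
The operator $C$ for this $p$-basis maps $x^{-n}yS$ into
$x^{-\lfloor n/p\rfloor}yS$. So we can assume that $a\in yS$.
Then $v(a)>0$, and the class of $\omega$ is zero.

(4) The map is onto on $p^r$-torsion for all $r$, and so it suffices
to prove injectivity on $p$-torsion. In type II, this follows from (2).
If $E/K$ is totally ramified of type I, then
$\cores[a,u,\pi_E)=[a,u,N\pi_E)$ for $a\in O_K$ and $u\in O_K^*$.
Under (1), this is the identity map of $\Br(\kappa)[p]$.
Otherwise $E$ has residue field $\kappa^{1/p}$. Fix a unit $u$ of $E$
with $\bar u\notin\kappa$. Each element of $H(E)[p]$ has the form
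$[a,u,\pi)$ with $a\in O_K$, and its corestriction is $[a,Nu,\pi)$.
The map $[\bar a,\bar u)\mapsto[\bar a,\bar u^p)=[\bar a^p,\bar u^p)$
is induced by the Frobenius isomorphism $\kappa^{1/p}\to\kappa$,
and so it is injective.
\end{proof}

A Brauer class is {\it tame} if it splits over the maximal unramified
extension $K^{\nr}$, and {\it wild} otherwise. Let $U^1$ be the group
of units congruent to 1. The following proof is by successive
approximation, as in Kato's treatment of 2-dimensional local fields
\cite{Kato79}.

\begin{proposition}
\label{symbol}
Let $K$ have type I or II, and let $\beta\in\Br(K)$ have order $p$.
If $\beta$ is wild, then it has index $p$, and $\beta\cup U^1=H(K)[p]$.
If $\beta$ is tame and $K$ has type II, then $\beta$ has index $p$,
and $M(\beta)=H(K)[p]$.
\end{proposition}

\begin{proof}
Write $\beta=[a,x)+[b,y)$. The form $w^px^iy^j(i\dlog x+j\dlog y)$
is exact for $w\in K$. Using this and the operator $C$ repeatedly,
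we can represent $\beta$ by a form
$$\omega_0+s\dlog x+t\dlog y,\qquad v(\omega_0)\geq0,\quad
s\in\bigoplus_{j\neq0}K^px^iy^j,\quad t\in\bigoplus_{i\neq0}K^px^i.$$
If $s$ and $t$ are in $O_K$, then $\beta$ is tame. In type II,
it then has the form $[c,x^iy^j)$ with $c$ as in Lemma \ref{H}(2),
and the conclusions for $\beta$ follow.

It remains to prove that $\beta$ is a symbol with
$\beta\cup U^1=H(K)[p]$ when $r=\min(v(s),v(t))$ is negative.
We have $v(s)\neq v(t)$. Let $(\phi,\psi)$ be $(s,x)$ if $v(s)=r$,
and $(t,y)$ if $v(t)=r$. In both cases, $\dlog\phi$ and $\dlog\psi$
form a basis of our lattice, and $\beta$ is represented by
$\phi\dlog\psi+\omega'$ with $v(\omega')=r'>r$.

Write $\omega'=t'\dlog\psi+s'\dlog\phi$, and put $e=-s'/\phi$.
Modulo exact forms and forms of valuation at least $2r'-r$, we have
\begin{align*}
(\phi+t')\dlog(\psi(1+e))&\equiv\phi\dlog\psi+t'\dlog\psi+\phi\,de\\
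&\equiv\phi\dlog\psi+\omega'.
\end{align*}
The pair $(\phi+t',\psi(1+e))$ again gives a basis of the lattice,
and the gap $r'-r$ has at least doubled. After finitely many steps,
$r'>0$, and so $\beta=[\phi,\psi)$.

Finally, for any $e$ with $v(e)\geq-r$, the class $\beta\cup(1+e)$
is represented by $\phi\dlog\psi\wedge de$, and hence
by $\phi e\dlog\phi\wedge\dlog\psi$. This gives every 2-form
of nonnegative valuation.
\end{proof}

\section{Division algebras over henselian fields}

We now determine the kernel and image of the reduced norm over the fields
of section \ref{symbols}. Call $\alpha\in\Br(K)\{p\}$ {\it pure}
if $K$ has type II, or if $K$ has type I and $\alpha$ has the same order
over $K^{\nr}$ as over $K$.

\begin{proposition}
\label{pure}
Let $\alpha$ be pure of order $p^r$. Then $\ind\alpha=p^r$,
$M(\alpha)=H(K)[p^r]$, $\Nrd(\alpha)=R(\alpha)$, and $SK_1(\alpha)=0$.
In type I, we also have $\alpha\cup U^1=H(K)[p^r]$.
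\end{proposition}

\begin{proof}
Use induction on $r$, the case $r=0$ being clear. Proposition \ref{symbol}
applies to $\beta=p^{r-1}\alpha$. Since $H(K)[p^r]$ is a free
$\Z/p^r$-module, the statements about $M(\alpha)$ and $U^1$ follow.

Let $E$ be a separable splitting field of $\beta$ of degree $p$.
In type I, it is not unramified. So $\cores\colon H(E)\to H(K)$
is bijective. Also, $\alpha_E$ is pure of order $p^{r-1}$, because
an extension of degree $p$ lowers the order of a class by a factor
of at most $p$. Thus $\ind\alpha=p^r$. Given $c\in R(\alpha)\subset R(\beta)$,
Theorem \ref{gille} lets us choose $E$ so that $c=N_{E/K}(e)$.
Then $\cores(\alpha\cup e)=0$, and so $e$ is in
$R(\alpha_E)=\Nrd(\alpha_E)$. Hence $c\in\Nrd(\alpha)$.

Separable extensions of degree prime to $p$ preserve purity.
By Lemmas \ref{wang} and \ref{subfield}, it remains to show that
$M(\alpha_E)=\res M(\alpha)$ when $E/K$ is cyclic of degree $p$
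and lowers the index. Such an $E$ splits $\beta$. Since $\cores$
is bijective and $\cores\circ\res=p$, we have
$\res H(K)[p^r]=H(E)[p^{r-1}]$, as required.
\end{proof}

For the next lemma, let $K$ have type I, and identify $H(K)$ with
$\Br(\kappa)\{p\}$. This is compatible with restriction and corestriction
for unramified extensions. A tame $p$-primary class has a unique expression
$\tau=\iota(\delta)+(\chi,\pi)$, with $\delta\in\Br(\kappa)\{p\}$
and $\chi\in H^1(\kappa,\Q_p/\Z_p)$. These classes form a divisible group.
Let $\kappa(\chi)$ be the cyclic extension defined by $\chi$,
and let $f$ be the order of $\delta$ over $\kappa(\chi)$. Since index equals
order over local and global fields, we have $\ind\tau=f\ord\chi$
\cite[Theorem 5.15]{JW}. For a unit $u$,
\begin{equation}
\label{tamecup}
\tau\cup(\pi^ju)=j\delta-(\chi,\bar u).
\end{equation}

Now let $\alpha\in\Br(K)\{p\}$ be arbitrary, of order $p^r$ over $K^{\nr}$.
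We attach to $\alpha$ the data $\delta,\chi,f$ of the tame class
$\tau=p^r\alpha$. By divisibility, $\alpha$ is a tame class plus a pure
class of order $p^r$. So Proposition \ref{pure} and (\ref{tamecup}) give
\begin{equation}
\label{image}
\alpha\cup U^1=H(K)[p^r],\qquad
M(\alpha)=\{\gamma: p^r\gamma\in\Z\delta+\Br(\kappa(\chi)/\kappa)\}.
\end{equation}

We will use the following choice of extensions. Let $N/\kappa$
be a finite Galois extension containing $\kappa(\chi)$, and let $S$
be a finite nonempty set of places of $\kappa$ containing those where
$\delta$ is nonzero. (If $\kappa$ is local, $S$ is its one place.)
A local field of characteristic $p$ has infinitely many cyclic extensions
of degree $p$. By weak approximation, we get:
\begin{itemize}
\item[($*$)] There is an unramified extension $T/K$ of degree $p$
such that $\bar T\otimes_\kappa N_w$ is a field for each completion $N_w$
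of $N$ above $S$.
\end{itemize}
Passing to $T$ preserves $r$ and $\ord\chi$. If $f>1$, it replaces $f$
by $f/p$, as one sees from local invariants.

\begin{lemma}
\label{structure}
Let $K$ have type I. Then $\Nrd(\alpha)=R(\alpha)$ and
$\ind\alpha=p^rf\ord\chi$. If $\alpha$ is not pure, then each element
of $SK_1(\alpha)$ is represented by some $a\in D$ such that $K(a)$ contains
a nontrivial unramified extension of $K$.
\end{lemma}

\begin{proof}
We first show that if $R(\alpha)$ contains a uniformizer $c$, then
$c\in\Nrd(\alpha)$ and $\ind\alpha\leq p^r\ord\chi$. Formula (\ref{tamecup})
with $\pi=c$ gives $\tau=(\chi,c)$, which settles the case $r=0$.
For $r>0$, choose $\chi_1$ with $p\chi_1=\chi$. The class
$\beta=p^{r-1}\alpha-(\chi_1,c)$ is wild of order $p$, and $\beta\cup c=0$.
By Proposition \ref{symbol} and Theorem \ref{gille}, $c=N_{E/K}(e)$
for a separable splitting field $E$ of $\beta$ of degree $p$. Here $E/K$
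is totally ramified and $e$ is a uniformizer. We have $e\in R(\alpha_E)$
by Lemma \ref{H}(4). The class $\alpha_E$ has order $p^{r-1}$
over $E^{\nr}$, and $p^{r-1}\alpha_E=(\chi_1,c)_E$ has character
$p\chi_1=\chi$. The claim follows by induction on $r$.

If $f=1$, then $\tau=(\chi,c)$ for some uniformizer $c$.
By (\ref{image}), we can multiply $c$ by an element of $U^1$ to put it
in $R(\alpha)$. In general, ($*$) gives an unramified extension
of degree $f$ over which $f$ becomes 1. So $\ind\alpha\leq p^rf\ord\chi$,
and $\Nrd(\alpha)$ contains an element of valuation $f$.

Let $c\in R(\alpha)\subset R(\tau)$. By (\ref{tamecup}), $f$ divides $v(c)$.
To show that $c$ is a reduced norm, we can therefore assume that it is
a unit. Then $\bar c$ is a norm from $\kappa(\chi)$. Reduced norms
over $\kappa(\chi)$ are surjective, and so $\bar c$ is even a norm
from a separable extension of $\kappa(\chi)$ that splits $\delta$.
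Let $T/K$ be the corresponding unramified extension. Then $\alpha_T$
is pure, and $c=N_{T/K}(c')$ for some $c'$. Let $T'/K$ be the Galois
closure of $T$. The class $\alpha\cup c'$ has corestriction zero in $H(K)$.
By section \ref{background}, it is the corestriction of an element
$\sum_g(g-1)\gamma_g$, with $g$ in the Galois group and
$\gamma_g\in H(T')[p^r]$. Write $\gamma_g=\alpha\cup u_g$, and set
$u=N_{T'/T}\prod_g g(u_g)/u_g$. Then $N_{T/K}(u)=1$, and $c'/u$ lies in
$R(\alpha_T)=\Nrd(\alpha_T)$. Hence $c\in\Nrd(\alpha)$.

Let $\bar D$ be the residue division algebra of $D$. Suppose that it is
a purely inseparable field extension of $\kappa$. For unramified $T/K$,
the ring $\bar D\otimes_\kappa\bar T$ is then a field, and so $D_T$ is
a division algebra. Taking $T$ to split $\tau$ gives $\ind\alpha=p^r$,
so that $\alpha$ is pure.

Suppose then that $\alpha$ is not pure. Some commutator in $D^*$
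has residue different from 1. This is clear if $\bar D$ is noncommutative.
Otherwise, use that conjugation by $D^*$ induces the full Galois group
of the separable closure of $\kappa$ in $\bar D$
\cite[Proposition 1.7]{JW}. So each element of $SK_1(\alpha)$ has
a representative $a$ with $\bar a\neq1$. If a $p$-power of $\bar a$
were in $\kappa$, then $\Nrd(a)=1$ would make $\bar a$ a $p$-power root
of unity, which is impossible. So $K(a)$ contains an unramified extension
$L\neq K$. By induction on the index, we also get
$$\ind\alpha=[L:K]\ind\alpha_L=[L:K]\,p^r\ind\tau_L\geq p^r\ind\tau.\qedhere$$
\end{proof}

\begin{theorem}
\label{local}
Let $K$ have type I, II or III. For every $\alpha\in\Br(K)\{p\}$,
we have $\Nrd(\alpha)=R(\alpha)$ and $SK_1(\alpha)=0$.
\end{theorem}

\begin{proof}
In type III, the first statement follows from Lemma \ref{H}(3) and
Theorem \ref{gille}. The second follows from Lemmas \ref{wang} and
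\ref{subfield}, by induction on the index. It remains to prove
that $SK_1(\alpha)=0$ when $K$ has type I and $\alpha$ is not pure.
Again use induction on the index. By Lemmas \ref{subfield} and
\ref{structure}, it suffices to show that $z_{E/K}=0$ when $E/K$ is
an unramified cyclic extension of degree $p$ that lowers the index.

Let $N=\bar E\,\kappa(\chi)$, and let $\gamma\in M(\alpha_E)^\sigma$.
Since $\bar E/\kappa$ is cyclic, $\gamma=\res\gamma_0$ for some
$\gamma_0\in\Br(\kappa)\{p\}$. By (\ref{image}), $N$ splits
$p^r\gamma_0-j\delta$ for some integer $j$. Any $\gamma_1$ with
$p^r\gamma_1=j\delta$ lies in $M(\alpha)$. Subtracting one, we can
assume that $N$ splits $p^r\gamma_0$.

If $f=1$, then the index formula shows that $E$ lowers the order
of $\chi$. So $N=\kappa(\chi)$, the class $\gamma_0$ lies in $M(\alpha)$,
and $z_{E/K}(\gamma)=0$.

If $f>1$, choose $T$ as in ($*$), with $S$ containing the places where
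$\gamma_0$ is nonzero. Then $\ind\alpha_T<\ind\alpha$, and so
$SK_1(\alpha_T)=0$. There is one place of $\bar T$ above each place in $S$.
Let $\gamma'\in\Br(\bar T)$ have the same local invariants as $\gamma_0$
at those places, and invariant zero elsewhere. Then $\cores\gamma'=\gamma_0$.
Above $S$, the extensions $N\bar T/\bar T$ and $N/\kappa$ have the same
local degrees. So $N\bar T$ splits $p^r\gamma'$, and $\res\gamma'$ lies in
$M(\alpha_{ET})^\sigma$. By Lemma \ref{wang},
$$z_{E/K}(\gamma)=z_{E/K}(\cores\res\gamma')
=\cores_{T/K}z_{ET/T}(\res\gamma')=0.\qedhere$$
\end{proof}

\section{Products of conjugates}

This section produces the flows that we will use for patching.
Borrowing a term from Gromov's work on the Oka principle \cite{Gromov},
define a {\it spray} on an affine scheme $\Phi$ of finite type over a field
to be a morphism $\mu$ from an open neighborhood of $0\times\Phi$
in $\mathbf{A}^M\times\Phi$ to $\Phi$, with $\mu(0,g)=g$. It is
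{\it dominating} at a point $g$ if $\Phi$ is smooth at $g$ and the
derivative of $t\mapsto\mu(t,g)$ at $0$ maps onto the tangent space.
The sprays below are algebraic versions of Goldman's twist flows
\cite{Goldman}.

\begin{proposition}
\label{flows}
Let $B$ be a central simple algebra over a field, and let
$a,c_1,\ldots,c_m\in B^*$ satisfy $\Nrd(a)=\prod\Nrd(c_i)$. Let $\Phi$
be the scheme of tuples $(g_1,\ldots,g_m)$ of units with
$$x_1x_2\cdots x_m=a,\qquad\text{where }x_i=g_ic_ig_i^{-1}.$$
Then $\Phi$ has a spray which is dominating at every point with
the following property: there are disjoint intervals $J_1<J_2<J_3$
in $\{1,\ldots,m\}$ such that each family $(x_r)_{r\in J_i}$
is a basis of $B$.
\end{proposition}

\begin{proof}
For a nonempty set $I\subset\{1,\ldots,m\}$, let $x_I$ be the product
of the $x_r$ for $r\in I$. For $l\notin I$, let $q_l$ be the product
of the $x_r$ with $r\in I$ and $r>l$. All products are in increasing order.
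Then
$$x_1\cdots x_m=x_I\prod_{l\notin I}q_l^{-1}x_lq_l.$$
Put $h=1+tx_I$. Replace $g_l$ by $hg_l$ for $l\in I$, and by
$hq_lh^{-1}q_l^{-1}g_l$ for $l\notin I$. This leaves every factor
on the right unchanged, and so it defines a one-parameter spray on $\Phi$.
Let $\mu$ be the composite of these sprays over all $I$ with $|I|\leq3$,
each with its own parameter.

Consider a point with the stated property, extending the base field
to make it rational. Write tangent vectors as $(v_ig_i)$ with $v_i\in B$,
and put $w_i=x_1\cdots x_i$, $w_0=1$. The derivative of the product map,
translated to the identity, is
$$\Pi(v)=\sum_i\big(w_{i-1}v_iw_{i-1}^{-1}-w_iv_iw_i^{-1}\big).$$
An element $b$ is orthogonal to the image of $\Pi$ under the reduced trace
form exactly when it commutes with all the $w_i$, that is, when it is
central. So $\Pi$ maps onto the Lie algebra of $SL_1(B)$. Hence $\Phi$
is smooth at our point, with tangent space $\ker\Pi$.

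The flow for $I$ has tangent vector $v^I$, with $v^I_l=x_I$ for $l\in I$
and $v^I_l=x_I-q_lx_Iq_l^{-1}$ for $l\notin I$. Suppose that a linear form
$\lambda(v)=\sum\Trd(\lambda_iv_i)$ vanishes on $v^I$ for all $|I|\leq3$.
We must show that it vanishes on $\ker\Pi$. Put
$$s_r=\lambda_1+\cdots+\lambda_r,\qquad s_0=0,\qquad
e_r=s_{r-1}x_r-x_rs_r.$$
The element $q_lx_Iq_l^{-1}$ is a cyclic rotation of the word $x_I$.
Collecting terms, we find that $-\lambda(v^I)$ is the sum over $r\in I$
of the reduced trace of the word $x_I$ with $x_r$ replaced by $e_r$.
Thus, for $i<j<k$,
\begin{align}
\Trd(e_ix_j+x_ie_j)&=0,\label{two}\\
\Trd(e_ix_jx_k+x_ie_jx_k+x_ix_je_k)&=0.\label{three}
\end{align}

Define linear maps $\phi_i\colon B\to B$ by $\phi_i(x_r)=e_r$
for $r\in J_i$, and let $\phi_i^*$ be the adjoint for the trace form.
By (\ref{two}), $e_r=-\phi_i^*(x_r)$ for all $r\notin J_i$. So
$\phi_j=-\phi_i^*$ whenever $i\neq j$. It follows that the three maps
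equal one map $\phi=-\phi^*$, and that $e_r=\phi(x_r)$ for every $r$.
Now (\ref{three}) says that $\phi$ is a derivation of $B$.
It is inner, say $\phi(x)=bx-xb$. Then
$(s_{r-1}-b)x_r=x_r(s_r-b)$ for all $r$, and so $s_r=b-w_r^{-1}bw_r$.
This means that $\lambda(v)=\Trd(b\,\Pi(v))$.
\end{proof}

\section{Patching}

We work with the patches of Harbater, Hartmann and Krashen \cite{HHK},
\cite{HHK2}. The aim of this section is to glue points of a variety
that has a spray.

Let $\X$ be a model of $F$, with reduced closed fiber $X$. Choose an
effective ample divisor $\Delta$ with no component in $X$ and with
$H^1(\X,O(\Delta))=0$. Let $\mathcal{P}$ be a finite set of closed points
of $X$ containing $\Delta\cap X$ and the singular points of $X$.
It meets every component of $X$. For a component $U$ of $X-\mathcal{P}$,
let $O_U$ be the ring of functions on the formal completion of $\X$
along $U$. For $P\in\mathcal{P}$, let $O_P$ be the complete local ring
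of $\X$ at $P$. A {\it branch} $\wp$ at $P$ is a height 1 prime of $O_P$
containing the maximal ideal $\m$ of $\Lambda$. Let $O_\wp$ be the
completion of the localization of $O_P$ at $\wp$.

These rings are regular domains. Write $F_U$, $F_P$, $F_\wp$ for their
fraction fields. Each $F_\wp$ is a 2-dimensional local field,
and so it has type I. Put
$$F_1=\prod_UF_U,\qquad F_2=\prod_PF_P,\qquad F_0=\prod_\wp F_\wp.$$
Then $F_1$ and $F_2$ are subrings of $F_0$, and $F_2$ is dense in $F_0$
for the product of the valuation topologies. Also put
$$O_1=\prod_UO_U,\qquad L_2=\prod_PO(\Delta)\otimes O_P,\qquad
O_0=\prod_\wp O_\wp.$$

\begin{lemma}
\label{additive}
We have $O_0=O_1+L_2$ and $F_1\cap F_2=F$.
\end{lemma}

\begin{proof}
For a line bundle $\mathcal{L}$ on $\X$, there is an exact sequence
\begin{multline*}
0\to H^0(\X,\mathcal{L})\to
\prod_U\mathcal{L}\otimes O_U\oplus\prod_P\mathcal{L}\otimes O_P\\
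\to\prod_\wp\mathcal{L}\otimes O_\wp\to H^1(\X,\mathcal{L})\to0.
\end{multline*}
Indeed, on each thickening $nX$ this is the Mayer--Vietoris sequence
for the affine open set $X-\mathcal{P}$ and the completions
at $\mathcal{P}$. The outer terms are finite there, and the inner terms
have surjective transition maps. So we can pass to the limit and apply
the theorem on formal functions. Taking $\mathcal{L}=O(\Delta)$ gives
the first statement.

For the second, it suffices to show that the poles of an element
of $F_1\cap F_2$ are bounded by a divisor on $\X$. For that, we check that no
height 1 prime $\mathfrak{p}$ of $O_U$ or $O_P$ lies over the generic
point of $\X$. If one did, the quotient by $\mathfrak{p}$ would be
a 1-dimensional domain, complete and finite modulo $\m$, hence finite
over $\Lambda$. Its fraction field would contain $F$, which is impossible.
\end{proof}

The next proof follows the successive approximation that underlies
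the factorization theorems of \cite{HHK} and \cite{GP}.

\begin{proposition}
\label{oka}
Let $\Phi$ be an affine $F$-scheme of finite type with a spray $\mu$.
Suppose that $\mu$ is dominating at a point $g_1\in\Phi(F_1)$,
and that $g_1$ is a limit in $\Phi(F_0)$ of points of $\Phi(F_2)$.
Then $\Phi(F)$ is not empty.
\end{proposition}

\begin{proof}
Fix a nonzero $\varpi\in\m$. Over each $F_\wp$, choose \'etale coordinates
$\xi$ on $\Phi$ at $g_1$. They are injective on a neighborhood of $g_1$
in $\Phi(F_0)$. Let $G$ be the derivative at $0$ of
$t\mapsto\xi\mu(t,g_1)$, and let $G'$ be a right inverse of $G$. Set
$$\Psi(t,t')=G'\big(\xi\mu(t,g_1)-\xi\mu(t',g_2)\big).$$
The map $\xi\mu$ is given by rational functions regular at $(0,g_1)$.
So we can choose $n_0$ large, and then $g_2\in\Phi(F_2)$ close to $g_1$,
with the following properties. First, for $t,t'\in\varpi^{n_0}O_0^M$,
the points $\mu(t,g_1)$ and $\mu(t',g_2)$ are defined and lie in the given
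neighborhood. Second, $\Psi(0,0)\in\varpi^{n_0}O_0^M$. Third, for such
$t,t'$ and for $h,h'\in\varpi^nO_0^M$ with $n\geq n_0$,
$$\Psi(t+h,t'+h')\equiv\Psi(t,t')+G'G(h-h')\pmod{\varpi^{n+1}O_0^M}.$$

If $\Psi(t,t')\in\varpi^nO_0^M$, use Lemma \ref{additive} to write
$-\Psi(t,t')=h-h'$ with $h\in\varpi^nO_1^M$ and $h'\in\varpi^nL_2^M$.
Since $G'G\Psi=\Psi$, we get $\Psi(t+h,t'+h')\in\varpi^{n+1}O_0^M$.
Starting from $(0,0)$, this process converges to $t\in O_1^M$ and
$t'\in L_2^M$ with $\Psi(t,t')=0$. So the $F_1$-point $\mu(t,g_1)$ equals
the $F_2$-point $\mu(t',g_2)$ in $\Phi(F_0)$. Its coordinates lie
in $F_1\cap F_2=F$.
\end{proof}

We pass from valuations to patches by a compactness argument, as in
Harbater, Hartmann, Karemaker and Pop \cite{HHKP}.

\begin{lemma}
\label{compact}
Consider a property of extension fields of $F$ which passes to larger fields,
and which holds for a field only if it holds for some finitely generated
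subextension. Suppose that it holds for the henselization of $F$ at each
valuation of rank 1 nonnegative on $\Lambda$. Then for suitable $\X$
and $\mathcal{P}$, it holds for all the fields $F_U$ and $F_P$.
\end{lemma}

\begin{proof}
Let $V$ be the set of valuations of $F$ dominating $\Lambda$. It is
compact in the constructible topology. Each $v\in V$ has a coarsening
of rank 1, and so the henselization of $F$ at $v$ has the property.
The henselization of the valuation ring is the direct limit
of the henselized local rings of models at the centers of $v$.
Hence there is a model $\X_v$ and a connected \'etale $\X_v$-scheme $\Y_v$
whose function field has the property, with a rational point
over the center of $v$. This point extends to a section over a locally closed
subset $Z_v$ of $\X_v$. The valuations with center in $Z_v$ form
an open subset of $V$, and finitely many of these subsets cover $V$.

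Let $\X$ dominate the corresponding models. Each point of $X$ is the center
of a valuation in $V$, and so it lifts to one of the $\Y_v$. For
$\mathcal{P}$ large enough, each $U$ also lifts to one of the $\Y_v$.
By Hensel's lemma, these lifts extend to the spectra of $O_P$ and $O_U$.
So each $F_P$ and $F_U$ contains the function field of some $\Y_v$.
\end{proof}

\section{The reduced Whitehead group}

In this section we prove the two main theorems. For a central simple
algebra $A$ over $K$ and a finite splitting field $L$, write
$\theta_L\colon K_2(L)\cong K_2(A_L)\to K_2(A)$ for the transfer.
The reduced norm $\Nrd\colon K_2(A)\to K_2(K)$ satisfies
$\Nrd\circ\theta_L=N_{L/K}$. We use the following result
\cite[Theorem 5(1) of the introduction, and Theorem 4.2.1]{Mats}.

\begin{theorem}
\label{mats}
(Matsukawa) Let $A$ be a central simple algebra over a 2-dimensional
local field $K$. Then $\Nrd\colon K_2(A)\to K_2(K)$ is an isomorphism,
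and $K_2(K)$ is generated by norms from finite splitting fields of $A$.
\end{theorem}

\begin{lemma}
\label{separable}
Let $K$ be a 2-dimensional local field of characteristic $p$, and let $A$
have index a power of a prime $\ell$. Then $K_2(A)$ is generated
by the elements $\theta_L\{u,w\}$ with $L$ a separable splitting field.
\end{lemma}

\begin{proof}
By Theorem \ref{mats}, we need to show that the quotient $Q$ of $K_2(K)$
by the norms from separable splitting fields is zero. It is killed
by the index. If $\ell\neq p$, the separable closure of $K$ in any finite
splitting field $L$ also splits $A$, and a $p$-power multiple of each symbol
in $K_2(L)$ comes from that subfield. So $Q=0$ by Theorem \ref{mats}.

Suppose that $\ell=p$, and let $\alpha$ be the class of $A$. The symbol
$\{c,w\}$ is zero in $Q$ for $c\in\Nrd(\alpha)$. By Theorem \ref{local},
$K^*/\Nrd(\alpha)$ embeds in $H(K)\cong\Q_p/\Z_p$, and so it is finite
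cyclic, say generated by $g$. Then $Q$ is generated by $\{g,g\}=\{-1,g\}$.
This is zero in $Q$, because $-1$ is a reduced norm.
\end{proof}

\begin{lemma}
\label{words}
Let $A$ be a central simple $F$-algebra of prime power index, and put
$A_i=A\otimes_FF_i$. Let $a\in GL(A)$ be a product of elementary matrices
over $A_1$ and also over $A_2$. Then there are indices $i_k\neq j_k$
for $1\leq k\leq m$ such that the equation
$$e_{i_1j_1}(u_1)\cdots e_{i_mj_m}(u_m)=a$$
has a solution in $A_1^m$ which is a limit in $A_0^m$ of solutions in $A_2^m$.
\end{lemma}

\begin{proof}
Let $S$ be the ring of sequences in $A_2$ that converge in $A_0$,
and let $I$ be the ideal of sequences with limit zero. By density, $S/I=A_0$.

We claim that $K_2(S)\to K_2(A_0)$ is onto. Take a generator
$\theta_L\{u,w\}$ as in Lemma \ref{separable}, on one factor of $A_0$.
The transfer is induced by an action of $L$ on a direct summand of a free
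module $A_0^r$. So our element is the Steinberg symbol of the commuting
matrices $u\oplus1$ and $w\oplus1$. These lie in an \'etale subalgebra
of $M_r(A_0)$, which has the form $F_0[y]$. Lift $y$ to $M_r(S)$.
Lift the coefficients of the two polynomials in $y$ to convergent
sequences in $F_2$. We get two commuting sequences of matrices
with invertible limits. After replacing finitely many terms by 1,
they are units in $M_r(S)$. Their symbol is the required lift.

Next, every element of $I$ is a product of two elements of $I$, since
we can divide it by a sequence of powers of $\varpi$ that tends to zero
slowly. Let $E(I)$ be the group generated by the $e_{ij}(u)$ with $u\in I$.
By a standard argument, $E(I)$ is normal in the stable elementary group $E(S)$.
Namely, the commutator relations handle conjugation of $e_{ij}(u)$
by any generator other than $e_{ji}(s)$. For that generator, first write
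$e_{ij}(u'u'')=[e_{ik}(u'),e_{kj}(u'')]$. Thus $K_1(S,I)=GL(S,I)/E(I)$.
The exact sequence
$$K_2(S)\to K_2(A_0)\to K_1(S,I)\to K_1(S)$$
\cite[Theorem 6.2]{Milnor} now shows that $GL(S,I)\cap E(S)=E(I)$.

Write $a$ as a word in elementary matrices over $A_1$. Lift the entries
of this word from $A_0$ to $S$, and let $b\in E(S)$ be the resulting product.
The constant sequence $a$ also lies in $E(S)$. So $b^{-1}a$ lies
in $E(I)$. This expresses $a$ as a word over $S$ whose entries converge
to those of the original word, followed by zeros.
\end{proof}

\begin{theorem}
\label{main}
Let $F$ be the function field of a curve over a local field
of characteristic $p$, or a finite extension of $\F_p((x,y))$. Then
$SK_1(A)=0$ for every central simple algebra $A$ over $F$.
\end{theorem}

\begin{proof}
By primary decomposition, we can assume that the index of $A$ is a power
of a prime $\ell$. We first check that $SK_1(A_K)=0$ for each henselization
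$K$ of type I, II or III. For $\ell=p$, this is Theorem \ref{local}.
For $\ell\neq p$, a field of type III has $\ell$-cohomological dimension
at most 2, where the vanishing is known \cite{Yan}, \cite{Sus85}.
Types I and II are covered by Soman's theorem \cite{Soman}. It gives
the vanishing for $\ell$-primary algebras over a henselian field
of $\ell$-cohomological dimension 3 and residue characteristic not $\ell$,
whose value group $\Gamma$ satisfies $1\leq\dim\Gamma/\ell\Gamma\leq3$.

Let $a\in GL(A)$ have reduced norm 1. By Lemma \ref{compact}, we can choose
the patches so that $a$ is trivial in $K_1(A_1)$ and in $K_1(A_2)$.
Apply Lemma \ref{words}, and let $B=M_n(A)$ be large enough to contain
all the matrices involved.

Fix $s\in F$ with $s\neq0,1$. Let $d_i\in B$ be the diagonal matrix
with $i$th entry $s$ and other entries 1. Then
$$e_{ij}(u)=(gd_ig^{-1})\cdot d_i^{-1},\qquad
\text{where }g=e_{ij}(u/(1-s)).$$
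Form a list of elements of $B^*$ beginning with
$d_{i_1},d_{i_1}^{-1},\ldots,d_{i_m},d_{i_m}^{-1}$. Continue it with three
copies of an $F$-basis of $B$ consisting of units. End it with the inverse
of the product of those three copies. The product of the whole list is 1.

Let $\Phi$ be the scheme of Proposition \ref{flows} for this list and for $a$.
By the displayed formula, each solution in Lemma \ref{words} gives a point
of $\Phi$, with all the remaining conjugating elements equal to 1.
The spray is dominating at such a point, because of the three bases.
Proposition \ref{oka} gives an $F$-point of $\Phi$. So $a$ is a product
of conjugates in $B^*$ of elements whose product is 1.
Therefore $a$ is trivial in $K_1(A)$.
\end{proof}

The same tools give the image of the reduced norm.

\begin{theorem}
\label{rost}
Let $F$ be as in Theorem \ref{main}, and let $A$ be a $p$-algebra over $F$,
with Brauer class $\alpha$. Then the sequence
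$$0\to K_1(A)\xrightarrow{\ \Nrd\ }F^*
\xrightarrow{\ \alpha\,\cup\ }H^3(F,\Q_p/\Z_p(2))$$
is exact. In particular, the Rost invariant of $SL_1(A)$ has trivial kernel
over $F$.
\end{theorem}

\begin{proof}
It remains to show that each $c\in R(\alpha)$ is a reduced norm. Let $\Phi$
be the $SL_1(A)$-torsor $\{y:\Nrd(y)=c\}$. The elements $e-beb^{-1}$,
with $e\in A$ and $b\in A^*$, span the elements of reduced trace zero.
So, for suitable $e_i$ and $b_i$, the formula
$$\mu(t,y)=y\prod_i[1+t_ie_i,\,b_i]$$
defines a spray on $\Phi$ which is dominating everywhere.

By Theorem \ref{local} and Lemma \ref{compact}, there are points
$y_1\in\Phi(F_1)$ and $y_2\in\Phi(F_2)$ for suitable patches.
By Theorem \ref{local} over the fields $F_\wp$, the element $y_2^{-1}y_1$
is a product of commutators in $A_0^*$. Approximate the entries of these
commutators by units of $A_2$. This shows that $y_1$ is a limit of points
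of $\Phi(F_2)$. By Proposition \ref{oka}, $\Phi$ has an $F$-point.
\end{proof}

\end{document}
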